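\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts,amssymb}

\newcommand{\SA}{{\mathcal{A}}}
\newcommand{\SB}{{\mathcal{B}}}
\newcommand{\SC}{{\mathcal{C}}}
\newcommand{\SF}{{\mathcal{F}}}
\newcommand{\SL}{{\mathcal{L}}}
\newcommand{\SN}{{\mathcal{N}}}
\newcommand{\SO}{{\mathcal{O}}}
\newcommand{\SP}{{\mathcal{P}}}
\newcommand{\ST}{{\mathcal{T}}}
\newcommand{\SV}{{\mathcal{V}}}
\newcommand{\SY}{{\mathcal{Y}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\up}{{}^*}
\newcommand{\word}{\mathsf{w}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CAT}{\operatorname{CAT}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\begin{document}

\title[Ample rational curves]{Ample rational curves
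and infinite fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a smooth complex projective surface with infinite
fundamental group which contains an ample irreducible rational curve
whose only singularities are nodes. This answers a question of Nori.
The surface is a finite cover of an orbifold obtained from an elliptic
surface by contracting the zero section. The proof that the group is
infinite uses a complex hyperbolic cone metric and the
local-to-global principle for hyperbolic groups.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth complex projective surface, and $C\subset X$ an
irreducible curve whose only singularities are $r(C)$ nodes. When $C$
is ample, the Lefschetz theorem gives a surjection
$$
\pi_1(C)\cong \pi_1(\wt C) * F_{r(C)} \to \pi_1(X),
$$
where $\wt C$ is the normalization and $F_r$ is free of rank $r$. The
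problem is to decide how much of $\pi_1(X)$ can be carried by the
nodes. By Nori's weak Lefschetz theorem \cite{No}, the image of
$\pi_1(\wt C)$ has finite index if $C^2>2r(C)$. This is the source of
his results on $\pi_1(X-C)$, among them Zariski's conjecture. Nori
asked what remains true if one only assumes $C^2>0$, and in
particular whether a surface containing a rational curve of positive
self-intersection must have finite fundamental group (see also
\cite[problem 2.4]{Li}).

In the range $0<C^2\leq 2r(C)$ most work has concerned linear
representations. G\'omez and Ramadas \cite{G-R} study those of
$\pi_1(X-C)$ in low rank by means of parabolic bundles, and Lasell and
Ramachandran \cite{L-R} study Nori's question by means of harmonic
maps. The question has a positive answer whenever the universal cover
of $X$ is holomorphically convex, hence for elliptic surfaces
\cite{G-S} and when $\pi_1(X)$ is linear \cite{EKPR}. Following a
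proposal of Bogomolov and Katzarkov \cite{B-K}, a surface whose
universal cover is not holomorphically convex was recently
constructed in \cite{OA}. The rational curves used there are
components of a fibre, so no combination of them has positive
self-intersection.

The main result of this paper is that the answer to Nori's question
is negative: \emph{there is a smooth complex projective surface with
infinite fundamental group containing an ample irreducible nodal
rational curve} (theorem \ref{main}).

The idea is as follows. A triangulation of the sphere with $4d$
triangles determines an elliptic surface, with a fibre of type $I_n$
over each vertex of degree $n$. In the Weierstrass model, with the
zero section contracted, this fibre becomes an ample nodal rational
curve on an orbifold. Its normalization has cone points of orders
$n,n,d$. If $n=2$ it is covered by $\PP^1$, and this is enough to
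produce $X$ and $C$. If instead the triangulation has no short
separating cycles, so that all degrees are at least $5$, the orbifold
has negative curvature and its group is infinite. The two conditions
are incompatible. We show that the group stays infinite if there is a
single vertex of degree $2$, provided it is surrounded by many layers
of vertices of large degree. The argument gives no explicit bound for
``many''.

The groups that occur are quotients of a free group by powers of
primitive elements, as in \cite{B-K} and \cite{Dl}. The metric is
Thurston's \cite{Th}; the icosahedron gives the ball quotient of one
of Livn\'e's lattices (cf.\ \cite{Par}). The curvature criteria we
use are due to Allcock \cite{A} and Panov \cite{Pan}, and the method
of shortest cuts in lemma \ref{area} goes back to Ol'shanskii
\cite{Ol}.

\section{Rational curves and coverings of orbifolds}
\label{coverings}

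By an orbifold we mean a smooth connected complex Deligne-Mumford
stack with projective coarse space and generically trivial isotropy.
Singularities of curves are understood in local charts, and $\pi_1$
is the orbifold fundamental group. An orbifold point is a point with
nontrivial isotropy.

\begin{proposition}
\label{orbifold}
There are an orbifold surface $\SY$, an ample irreducible curve
$\SC\subset\SY$ and a line bundle $\SL$ on $\SY$ such that:
\begin{enumerate}
\item[(i)] $\pi_1(\SY)$ has an infinite word hyperbolic quotient.
\item[(ii)] The only singular point of $\SC$ is a node with isotropy
group $\{\pm1\}$. The normalization of $\SC$ is $\PP^1$ with three
cone points, of orders $2,2,d$, the first two lying over the node.
\item[(iii)] The isotropy groups at points of $\SC$ act faithfully on
$\SL$. Every nontrivial element of an isotropy group of $\SY$ which
fixes a curve in the local chart acts nontrivially on $\SL$.
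\end{enumerate}
\end{proposition}

The proof is given in section \ref{prooforbifold}, after the
preparations of sections \ref{elliptic} and \ref{reflections}. Here
we remove the orbifold points while keeping the curve rational and
irreducible.

\begin{lemma}
\label{cover}
Let $\SY$ be an orbifold surface, and $\SC\subset\SY$ an irreducible
nodal curve with finitely many orbifold points. Assume that $\SC$ has
a finite \'etale cover $C_0$ which is an irreducible nodal rational
curve without orbifold points. Let $\SV$ be a bundle of rank two such
that the isotropy groups at points of $\SC$ act faithfully on the
fibres of $P=\PP(\SV)$.

Then there is a smooth connected surface $\SY'\subset P$, finite over
$\SY$, in which the preimage of $\SC$ is an irreducible nodal rational
curve without orbifold points. Moreover $\SY'$ contains no
irreducible component of the set of orbifold points of $P$.
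\end{lemma}

\begin{proof}
Take a general map from $\PP^1$ to the normalization of $C_0$, and
over each node of $C_0$ identify the preimages of the two branches in
pairs. We get an irreducible nodal rational curve $C_1$ and a finite
flat map $\nu:C_1\to\SC$, \'etale over the nodes and the orbifold
points. We take its degree $e$ so divisible that, at every point of
$\SY$, the forms of degree $e$ on the fibre of $\SV$ invariant under
the isotropy group have no common zero and span a space of dimension
at least $3$.

Let $H$ be the pullback of an ample line bundle on the coarse space,
let $k\gg0$, and let $\phi$ be a general section of
$\nu^*(\SV^*\otimes H^k)$. Its kernel defines a lift
$\psi:C_1\to P$. Finitely many jets of $\phi$ can be prescribed
independently, and over an orbifold point a general point of the
fibre has a free orbit. Hence $\psi$ is an embedding over the nodes
and orbifold points of $\SC$, and elsewhere an immersion with only
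transverse double points. Its image $C'$ is an irreducible nodal
rational curve without orbifold points. It is the zero scheme in
$P|_\SC$ of the norm of $\phi$, a section of
$S^e\SV^*\otimes H^{ke}$ on $\SC$.

By Serre's theorems this section extends to $\SY$. We can choose the
extension to have any invariant value at a given point outside $\SC$,
or any normal derivative at a given smooth non-orbifold point of
$\SC$. Let $\SY'$ be the zero locus of a general extension. It
contains no fibre of $P$, since that is a condition of codimension at
least $3$, and it satisfies the last assertion. It is smooth outside
$C'$ by Bertini's theorem. It is smooth at the smooth points of $C'$,
and also over the nodes of $\SC$, where it is \'etale over $\SY$. At
the other nodes of $C'$ it is smooth because the normal derivative is
not zero. Each component of $\SY'$ maps onto $\SY$ and so meets $C'$.
Therefore $\SY'$ is connected.
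\end{proof}

\begin{theorem}
\label{main}
There is a smooth complex projective surface $X$ with infinite
fundamental group which contains an ample irreducible rational curve
$C$ whose only singularities are nodes. In fact $\pi_1(X)$ has an
infinite word hyperbolic quotient.
\end{theorem}

\begin{proof}
Take $\SY,\SC,\SL$ as in proposition \ref{orbifold}. The
normalization of $\SC$ is the quotient of $\PP^1$ by a dihedral group
of order $2d$. Each cone point of order $2$ has $d$ preimages, and
identifying these two sets by a bijection gives a cover $C_0$ as in
lemma \ref{cover}. We apply the lemma three times.

First take $\SV=\SO\oplus\SL$. By (iii) the orbifold points of
$\PP(\SV)$ form a set of dimension at most one, so the resulting
surface $\SY_1$ has finitely many orbifold points. Its isotropy
groups therefore act freely on the nonzero tangent vectors.

Next take $\SV=T\SY_1$. We obtain a surface $\SY_2$ with finitely
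many orbifold points, whose isotropy groups act faithfully on the
tautological line bundle $\SL_2$.

Finally take $\SV=\SO\oplus\SL_2$. Now $\PP(\SV)$ has finitely many
orbifold points, so the resulting surface $X$ has none.

The map $X\to\SY$ is finite. Hence the preimage $C$ of $\SC$ is
ample, and the image of $\pi_1(X)$ has finite index in $\pi_1(\SY)$.
A subgroup of finite index in an infinite hyperbolic group is
infinite and hyperbolic.
\end{proof}

The preimage of $C$ in the universal cover of $X$ is a connected
infinite union of compact rational curves. So this cover is not
holomorphically convex, and by \cite{EKPR} the group $\pi_1(X)$ is
not linear.

\section{Elliptic surfaces of negative curvature}
\label{elliptic}

We begin with a triangulation $\ST=\ST_m$ of the sphere for each even
$m\geq8$. Put three $m$-gons around a vertex, and surround them by
$m$ successive layers of $m$-gons. To form a layer, draw outward from
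the boundary vertices enough edges, with distinct endpoints, to bring
their degrees up to $m$, and join consecutive endpoints by paths.
Call the resulting disc $\Delta$. By induction, all the successive
boundary cycles have even length. Attach a pentagon to each boundary
edge of $\Delta$, adjacent pentagons sharing a side. Take this disc
and its mirror image, and join corresponding boundary vertices of
degree two by edges. This closes the sphere with a ring of hexagons,
and the graph obtained has an even number of edges. Colour its
vertices black, put a white vertex in each face, and join it to the
vertices of that face. This is $\ST$.

The number of triangles is a multiple $4d$ of $4$, and each triangle
has one white vertex. We write $n_v$ for the degree of a vertex $v$.
The centres $v_0,v_\infty$ of the two discs are the \emph{poles}.
They have degree $6$. The dihedral group $D_3$ of order $6$ acts on
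$\ST$ fixing the poles, so $3$ divides $d$. We need three more
properties.
\begin{enumerate}
\item[(T1)] All degrees are at least $5$, every cycle of length $3$
bounds a triangle, and every cycle of length $4$ has a diagonal.
\item[(T2)] A vertex at distance less than $m$ from a pole, other
than the pole, has degree at least $m$. A simple cycle of length
$k<m/2$ at distance less than $m/2$ from a pole bounds a disc with at
most $k$ triangles.
\item[(T3)] A path which stays at distance more than $2$ from the
poles, and joins a vertex to its image under a rotation of order $3$,
has length at least $m-2$.
\end{enumerate}
Property (T1) holds because the black graph has girth at least $5$,
two faces meet in at most a vertex or an edge, and a path of length
at most $2$ between vertices of a face lies on its boundary. For
(T2), a triangulated disc with $k$ boundary edges satisfies
$\sum(n_v-6)\leq2k-6$, the sum being over interior vertices. So the
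disc bounded by the cycle in $\Delta$ has no interior vertex except
possibly the pole. For (T3), collapse each layer onto its inner
boundary. This projects the path to the first boundary cycle, which
has length $3(m-2)$, without increasing its length.

The Belyi map $j$ of $\ST$ has a pole of order $n_v$ at each vertex
$v$, a triple zero at the centre of each triangle, and a double zero
of $j-1728$ at the midpoint of each edge. Hence
$j=1728\cdot4g_2^3/(4g_2^3+27g_3^2)$, for forms $g_2,g_3$ in $s,t$ of
degrees $4d,6d$. We put $v_0$ at $s=0$ and $v_\infty$ at $t=0$. Let
$$
Y=\{\eta^2=\xi^3+g_2(s,t)\,\xi+g_3(s,t)\}\subset\PP(1,1,2d,3d).
$$
This is a Weierstrass surface with its zero section contracted to a
point $o$, near which it is $\CC^2_{s,t}/\mu_d$. The fibre $V_v$ over
a vertex is a nodal cubic, and $Y$ has an $A_{n_v-1}$ singularity at
the node. We regard $Y$ as an orbifold through these quotient
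singularities. Let $\wt Y$ be its universal cover and
$\Gamma=\pi_1(Y)$.

\begin{lemma}
\label{catminusone}
There is a metric on $\PP(1,2,3)$, independent of $m$, whose pullback
by the finite map $(\xi,g_2,g_3):Y\to\PP(1,2,3)$ makes $\wt Y$ a
$\CAT(-1)$ space. In particular the isotropy groups of $Y$ inject
in $\Gamma$.
\end{lemma}

\begin{proof}
Fix $\theta$ slightly smaller than $\pi/2$. Consider flat metrics on
$\PP^1$ with angle defects $\pi-\theta$ at the three roots of the
cubic, $\theta$ at $\xi$, and $\pi+2\theta$ at infinity. By
\cite{Th} their moduli space is complex hyperbolic; we normalize the
curvature to lie in $[-4,-1]$. Its completion is a cone manifold,
obtained by letting sets of points with total defect less than $2\pi$
collide. The cone angle along the collision of two labelled points is
$2\pi$ minus their total defect. The sets that can collide are the
proper subsets of the four finite points. So the completion, with the
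roots unordered, is $\PP(1,2,3)$.

On $Y$ the angle $\pi$ along $\eta=0$ is doubled, and the metric is
smooth outside the fibres $V_v$. The cone angle along $V_v$ is
$n_v\theta>2\pi$. In the chart at its node, the tangent cone is the
product of two plane cones of this angle, hence $\CAT(0)$. In the
chart at $o$ it is a polyhedral K\"ahler cone on $\CC^2$, on whose
unit sphere the circle of scalars acts freely. The quotient of the
unit sphere is $\ST$, made of equilateral triangles of curvature $4$
and angles $\theta$.

For $\theta=\pi/2$, property (T1) implies that this surface has no
closed geodesic of length at most $\pi$, and the same then holds for
nearby $\theta$ (Gromov and Moussong, see \cite[appendix I.6]{Da}).
Such a geodesic would lie in a full subcomplex with a bounded number
of vertices. There are finitely many such complexes, so one $\theta$
works for all $m$. Thus the quotient is $\CAT(4)$. Panov's theorem
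\cite[thm 1.1]{Pan} says that in this situation the cone is
$\CAT(0)$.

We now use Allcock's extension theorem \cite[thm 3.1]{A}. A complete
geodesic space with a nonempty closed convex subset $\Sigma$ is
$\CAT(-1)$ if: (A) geodesic triangles with a vertex in $\Sigma$
satisfy the $\CAT(-1)$ inequality; (B) the tangent cones at points of
$\Sigma$ are $\CAT(0)$; and (C) for some $\lambda>0$, the closed ball
of radius $\lambda\dist(z,\Sigma)$ about each $z\notin\Sigma$ is
complete and $\CAT(-1)$.

Apply it first to the complex hyperbolic plane $H_\alpha$ with cone
angle $\alpha\geq2\pi$ along a line $\Sigma$. Conditions (B) and (C)
are clear. A triangle as in (A) lifts to the infinitely ramified
cover, which is $\CAT(-1)$ by \cite[thms 1.2, 1.3]{A}, and the
projection does not increase distances. So $H_\alpha$ is $\CAT(-1)$.

Apply it next to the complex hyperbolic cone on which a chart at a
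node or at $o$ is modelled, with $\Sigma$ the apex. We have checked
(B). The cone over a small ball in the link embeds in some
$H_\alpha$, which gives (C). It also gives (A) for very thin
triangles, and the general case follows by subdividing the side
opposite to the apex and using Alexandrov's lemma.

So the charts of $Y$ are locally $\CAT(-1)$, and the lemma follows
from the Cartan-Hadamard theorem for orbifolds
\cite[III.$\mathcal G$.2.15]{B-H}.
\end{proof}

We now describe the groups. Let $F$ be the free group on $x,y$, and
put
$$
c=xyx^{-1}y^{-1},\qquad a=xy^{-1}.
$$
Then $(a,y)$ is also a basis with commutator $c$. We identify $F$
with the inner automorphisms in $\SA=\Aut F$. Let $M$ be the quotient
of $\PP(1,2,3)$ by complex conjugation. Outside the discriminant it
is the moduli orbifold of tori with two marked points, with
orientation reversing isomorphisms allowed, and its fundamental group
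is $\SA$. The local group at the image of $o$ is the stabilizer $\SB$
of $\{c,c^{-1}\}$, and $\SA=F\SB$. The local monodromies around the
discriminant are the \emph{twists}, that is, the conjugates of
$$
\sigma:\ a\mapsto a,\quad y\mapsto ya .
$$

Primitive elements up to conjugation and inversion are the vertices,
or slopes, of the Farey tessellation $\SF$. Each twist has a slope,
that of $\sigma$ being $a$. The triangulation $\ST$ is a quotient of
$\SF$, and we arrange that $a$ maps to $v_0$ and $y$ to a white
vertex. The branched covering $\wt Y\to M$ belongs to the subgroup
$\SN\subset\SA$ generated by the elements $T^{n_v}$, where $T$ is a
twist with slope over $v$. The group $\Gamma$ is the image of $F$ in
the quotient by $\SN$ of its normalizer. The isotropy group at $o$ is
generated by $c$, which has order $d$.

For $u=x,y$, let $r_u$ be the automorphism which fixes $u$ and
inverts $a$. We have
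\begin{equation}
\label{identities}
r_y\sigma r_y=\sigma^{-1},\qquad r_x=a(\sigma^2r_y)a^{-1},\qquad
a^{2i}=(a^ir_ya^{-i})r_y .
\end{equation}
The involution $\rho=ar_y$ inverts $c$. The infinite dihedral group
$W=\langle\rho,\sigma^2\rangle\subset\SB$ acts on $\ST$ through
$D_3=W/\langle\sigma^6\rangle$. So
$$
L_0=F\rtimes W=\langle F,r_x,r_y\rangle
$$
normalizes $\SN$, and its image $\Gamma^\pm=\Gamma\rtimes D_3$ acts
isometrically on $\wt Y$. The stabilizer of a lift of $o$, which we
also call $o$, is $S=\langle c\rangle\rtimes D_3$. The group we want
to prove infinite is
$$
G=\Gamma^\pm/\langle\!\langle r_x,r_y\rangle\!\rangle .
$$

A \emph{frame} is an element $\omega$ of
$\Omega=(\SN\cap\SB)\backslash\SB$. It defines a homomorphism
$F\to\Gamma$, and we write $p_\omega,q_\omega$ for the images of
$a,y$. It lies over a flag of $\ST$, whose vertex is the slope of
$p_\omega$. The group $\SB$ acts on $\Omega$ on the right, and $S$
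acts freely on the left. Let $\SP$ be the presentation with
generators the elements of $S$ and the symbols $p_\omega,q_\omega$,
and with the following relations.
\begin{enumerate}
\item[(a)] The multiplication table of $S$, and
$p_{\gamma\omega}=\gamma p_\omega\gamma^{-1}$,
$q_{\gamma\omega}=\gamma q_\omega\gamma^{-1}$ for $\gamma\in S$.
\item[(b)] $[p_\omega,q_\omega]=c^{\pm1}$, according to the
orientation of $\omega$; and, for $\beta$ in a fixed finite
generating set of $\SB$, the relations expressing
$p_{\omega\beta},q_{\omega\beta}$ in $p_\omega,q_\omega$ as
$\beta(a),\beta(y)$ are expressed in $a,y$.
\item[(c)] $p_{\omega\sigma^j}=p_\omega$ and
$q_\omega^{-1}q_{\omega\sigma^j}=
q_{\omega\sigma^i}^{-1}q_{\omega\sigma^{i+j}}$, for all $i,j\in\ZZ$.
\end{enumerate}
These hold in $\Gamma^\pm$, and their lengths are bounded
independently of $m$.

Fix a nonprincipal ultrafilter on the set of indices $m$. From now on
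assertions are made for almost all $m$, and \emph{bounded} means
bounded independently of $m$. We write $\up Z$ for the ultraproduct
of sets $Z=Z_m$. Let $\Gamma_\infty$ be the group whose generators
and relators are the ultraproducts of those of $\SP$. Words in it
have ordinary finite length. The notation $\langle c\rangle$ will
refer to ordinary powers of $c$.

\begin{lemma}
\label{presentation}
$\SP$ is a presentation of $\Gamma^\pm$, and satisfies a linear
isoperimetric inequality with bounded constant. The map
$g\mapsto go$ is a quasi-isometry from its Cayley graph to $\wt Y$,
with bounded constants.
\end{lemma}

\begin{proof}
The generators move $o$ a bounded distance, because $\SB$ fixes a
point in the universal branched cover of $M$. The quotient
$\wt Y/\Gamma^\pm$ has bounded diameter, because $o$ is the only
point of $Y$ over its image in $M$. We will show that
$\Gamma_\infty\to\up\Gamma^\pm$ is injective, and that its image
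contains all elements which move $o$ a finite distance. This says
that trivial words of bounded length have bounded area, and that
elements of bounded displacement have bounded length. The second fact
gives the quasi-isometry. The Cayley graph is then hyperbolic with
bounded constant, so there is a Dehn presentation with relators of
bounded length. The first fact now gives the isoperimetric
inequality.

Triangulate $M$ finely, compatibly with its strata. Each simplex
$\kappa$ has a local group $\SA_\kappa\subset\SA$, and the branched
covering belonging to a right $\SA$-set $Z$ has $Z/\SA_\kappa$ as its
set of simplices over $\kappa$. For $\wt Y$ we have
$Z=\SN\backslash\SA=\Gamma^\pm\times_S\Omega$. Up to conjugation,
$\SA_\kappa$ is finite, or a finite extension of
$\langle\sigma\rangle$, except at two vertices. There it is $\SB$, or
a finite extension of $\langle\sigma,\sigma'\rangle$ with
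$\sigma'=y^{-1}\sigma y$.

Put $Z'=\Gamma_\infty\times_{\up S}\up\Omega$. Let $\up\SB$ act on
the second factor, and let a word $f$ in $a,y$ act by
$(g,\omega)f=(gf(p_\omega,q_\omega),\omega)$. By (a) and (b) this
defines an action of $\SA$. The fixed subgroup of $\sigma$ in $F$ is
$\langle a,c\rangle$, so the normalizer of $\langle\sigma\rangle$ in
$\SA$ is generated by $a$ and elements of $\SB$. By (c), $a$ commutes
with $\sigma^j$ on $Z'$ for all $j\in\up\ZZ$. Hence $T^j$ acts in a
well defined way for every twist $T$ and every $j\in\up\ZZ$. We have
$$
(g,\omega)\sigma'^{\,j}=(g\,q_\omega^{-1}q_{\omega\sigma^j},\,
\omega\sigma^j),
$$
and by (c) this commutes with all $\sigma^i$. So all the groups
$\up\SA_\kappa$ act compatibly on $Z'$, and we obtain a complex $Y'$
with simplices $Z'/\up\SA_\kappa$, mapping to the ultraproduct of the
complexes $\wt Y$.

An element of $\up\SA_\kappa$ which fixes a point of $\up Z$ fixes
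its preimages in $Z'$. This is clear for $\up\SB$. For the other
local groups, the stabilizer is trivial or consists of products of
powers of $\sigma$ and $\sigma'$ with exponents divisible by $n_v$,
and the formula above applies. Therefore $Y'$ is a covering of a
component of the ultraproduct. It is connected, since $\SA$ and
$\up\SB$ together act transitively on $Z'$.

That component is simply connected. Indeed, a loop of bounded length
in the $\CAT(-1)$ space $\wt Y$ bounds a disc with bounded Lipschitz
constant. The open stars in $M$ have a Lebesgue number, so this disc
has a simplicial approximation with a bounded number of triangles.
Thus $Y'$ maps isomorphically onto the component. Looking at the
simplices of top dimension, we get both assertions about
$\Gamma_\infty$.
\end{proof}

\begin{lemma}
\label{centralizer}
For each $R$ there is $R'$, independent of $m$, with the following
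property. If $h\in\Gamma^\pm$ moves two points $z,z'\in\wt Y$ by at
most $R$, then $\dist(z,gz')\leq R'$ for some $g\in\Gamma^\pm$
commuting with $h$.
\end{lemma}

\begin{proof}
The Lebesgue number gives $\epsilon>0$ such that an element moving a
point by less than $\epsilon$ fixes a vertex at bounded distance from
it. If $h$ has no fixed point, its translation length is at least
$\epsilon$. By the $\CAT(-1)$ inequality $z$ and $z'$ are at bounded
distance from its axis, and we take for $g$ a power of $h$.

Otherwise the displacement of $h$ decreases exponentially along a
geodesic towards its fixed set $\Phi$, so $z$ and $z'$ are at bounded
distance from $\Phi$. It is enough to bound the diameter of the
quotient $Q$ of $\Phi$ by the centralizer of $h$. We may assume that
$h\neq1$ and that $\Phi$ is not a point. Nontrivial elements of
$\Gamma$ have isolated fixed points, so $h$ has order $2$ or $3$ and
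acts nontrivially on $\ST$.

A vertex of $Q$ is determined by an orbit of vertices of $\wt Y$ and
a conjugacy class of elements of order $2$ or $3$ in the stabilizer.
The stabilizer has a cyclic normal subgroup of index at most $6$, so
the number of such classes is bounded. Hence $Q$ has a bounded number
of vertices over $o$, and over each closed triangle of $\ST$. If $h$
has order $3$, then $\Phi$ lies over the poles and we are done.

If $h$ has order $2$, it induces a real structure on $Y$, and $\Phi$
lies over the real circle of the base. Over an arc of this circle
between consecutive vertices, the real structure acts on the homology
of the fibres with eigenvalues $1$ and $-1$. The eigenvectors are the
vanishing cycles at the two ends. So at every second vertex $v$ it
preserves the oriented vanishing cycle, and exchanges the two
branches at the node. In the chart at such a node the base coordinate
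is $z_1z_2$, and a fixed plane $z_2=\lambda\bar z_1$ lies over a ray.
Therefore $\Phi$ can pass from one side of $V_v$ to the other only
through the real circle of the normalization of $V_v$. This circle
contains $o$ and has bounded length. If we remove from $Q$ a bounded
neighbourhood of its vertices over $o$, each remaining component lies
over at most two arcs, and has a bounded number of vertices. So $Q$
has bounded diameter.
\end{proof}

We present $G$ by $\SP$ together with the two relators $r_x,r_y$.

\begin{lemma}
\label{area}
If a word $\word$ of length $\ell$ is equal in $\Gamma^\pm$ to a
product of $n$ conjugates of $r_x$ and $r_y$, then its area in $G$ is
at most a bounded multiple of $\ell+n$.
\end{lemma}

\begin{proof}
Consider a disc with boundary $\word$ and $n$ holes, each labelled
$r_x$ or $r_y$. A \emph{cut} is a tree in the disc joining the holes
to the base point, with edges labelled by elements of $\Gamma^\pm$,
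such that the word read around the disc cut open along the tree is
trivial. Cuts exist by hypothesis. Give an edge with label $e$ the
length $\dist(o,eo)$, and choose a cut of least total length. We may
assume that it has at most $2n$ edges. By lemma \ref{presentation} it
is enough to show that its length is $O(\ell+n)$.

The trivial word gives a geodesic polygon in $\wt Y$ with
$k=O(\ell+n)$ sides. By Reshetnyak's theorem \cite{Re} it is the
image of the boundary of a convex hyperbolic polygon, with the same
side lengths, under a map which does not increase distances. The
latter polygon has area less than $\pi k$. So the boundary points at
which the inward normal of length $1$ misses the cut locus have
measure less than $\pi k$. The cut locus has at most $2k$ edges, each
of which pairs intervals on two sides. Hence, if the perimeter
exceeds $(4R+\pi)k$, two sides contain oppositely oriented segments
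$I,J$ of length $R$ with corresponding points at distance at most
$2$. For large $R$ both sides come from edges of the tree. We show
that the cut can then be shortened. Fix a large constant $R_1$, and
take $R$ much larger.

Suppose that $I$ and $J$ have corresponding subsegments $I',J'$ of
length $R_1$ which are disjoint in the tree. Subdivide the tree at
their endpoints, using nearby points of the orbit of $o$. Of the two
paths in the tree joining corresponding endpoints, one contains $I'$.
Join the ends of that path by a new edge across the cut-open disc,
labelled so that both new regions have trivial words. All this adds a
bounded length. Deleting $I'$ gives a cut again, and it is shorter if
$R_1$ is large.

Otherwise $I$ and $J$ lie on the two sides of one edge, and are
shifted along it by less than $2R_1$. Let $e$ be its label and $h_0$
the word read around the subtree beyond it. After a translation the
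two sides are $[o,eo]$ and $h[o,eo]$, where $h=eh_0e^{-1}$. So $h$
moves two points $z,z'$ of $[o,eo]$, in this order and at distance
$R$, by at most $2R_1+2$. Take $g$ as in lemma \ref{centralizer} and
replace $e$ by $ge$. This does not change $h$, and it shortens the
edge if $R>R'$.
\end{proof}

\section{Products of reflections}
\label{reflections}

In a group containing $r_x$ and $r_y$, the \emph{norm} $\|g\|$ is the
least number of their conjugates with product $g$. A bar will denote
the quotient by their normal closure. By (\ref{identities}),
\begin{equation}
\label{small}
\|a^{2i}\|\leq2,\qquad\|\sigma^{2i}\|\leq2,\qquad
\ol L_0=\ol F=\langle x,y\mid (xy^{-1})^2\rangle .
\end{equation}
The aim of this section is the following result.

\begin{proposition}
\label{linear}
There is a constant $\lambda$ such that every word of length $\ell$
in the generators of $\Gamma_\infty$ which is trivial in
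$\ol\Gamma_\infty$ has norm at most $\lambda\ell$. Moreover
$\ol\Gamma_\infty$ has an element $g$ such that $g^i$ has length at
least $i$ for all $i>0$.
\end{proposition}

We first write $\Gamma_\infty$ as an iterated amalgam. Divide
$\up\Omega$ into \emph{classes}, two frames being in the same class
if they are related by finitely many moves in $\SB$ and moves
$\sigma^j$ with $j\in\up\ZZ$. A class lies over a connected component
of $\up\ST$. Each relation (b) or (c) involves a single class. So
$\Gamma_\infty$ is the amalgam of $\up S$ with one group for each
orbit of classes, along the stabilizer of that class. These
stabilizers inject, since they inject in $\up\Gamma^\pm$.

By (T2) the component of $v_0$ in $\up\ST$ is simply connected. Call
two triangles equivalent if they are joined by a finite gallery, and
call the equivalence classes \emph{blocks}. The blocks of this
component are attached to one another at vertices, in the pattern of
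a tree. Each is a copy of $\SF$, except the block of $v_0$, which is
$\SF/\langle\sigma^6\rangle$. The triangles at a vertex $u\neq v_0$
form a torsor under the abelian group
$$
A_u=\up\ZZ/n_u\up\ZZ\supset\ZZ,
$$
and the blocks at $u$ correspond to the cosets of $\ZZ$. The
stabilizer in $\SB$ of the slope $a$ normalizes
$\langle\sigma\rangle$. Following the tree outward, we see from this
that the frames in the class of the base frame form a single
$\SB$-orbit over each block. In particular the stabilizer of this
class is $\langle c\rangle\rtimes D_3$.

No class in another orbit is stabilized by $\sigma^2$. By (T3) such a
class would lie over the component of $v_\infty$. In the chart at $o$
we have $\sigma^2=(\zeta,1)$, with $\zeta$ a cube root of unity,
while $c$ is a scalar. By the symmetry between the poles, the
holomorphic elements stabilizing the class are generated by $c$ and
$(1,\zeta)$. They do not include $(\zeta,1)$, because $(\zeta,\zeta)$
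is not an ordinary power of $c$.

It is convenient to drop the relation $\sigma^6=1$. We replace $D_3$
by $W$, and the block of $v_0$ by $\SF$, repeating periodically
everything attached to it. This gives a group $E$ with
$\Gamma_\infty=E/\langle\!\langle\sigma^6\rangle\!\rangle$ and
$\ol E=\ol\Gamma_\infty$. It is the amalgam of
$S'=\up\langle c\rangle\rtimes W$ with a group $L$ along
$S_0=\langle c\rangle\rtimes W$, and with groups $E_k$ along
subgroups $S_k$ such that
\begin{equation}
\label{far}
S_k\cap\langle\sigma^2\rangle=\langle\sigma^6\rangle,\qquad
\langle\sigma^6\rangle \text{ is normal in } E_k .
\end{equation}

The group $L$ belongs to the class of the base frame. Say that the
block of $v_0$ has level $0$, the blocks attached to it have level
$1$, and so on. The \emph{new} vertices of a block are those other
than $v_0$ and the vertex at which it is attached to the previous
level. Relations (b) and (c) say that $L=F_\infty\rtimes W$, where
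$F_\infty$ is the union of groups $F=F_0\subset F_1\subset\cdots$
built as follows. Each block of level $i$ has a free group
$K\subset F_i$ of rank two, whose frames are its bases with
commutator $c^{\pm1}$. For each new vertex of such a block choose a
frame $(u,w)$ with $u$ of that slope, and amalgamate $A_u$ along
$\langle u\rangle=\ZZ$. The result is $F_{i+1}$. We write the
elements of $A_u$ as powers $u^\alpha$. The blocks of level $i+1$ at
$u$ have the groups
$$
K_{u,\alpha}=\langle u,wu^\alpha\rangle,
$$
where $\alpha$ runs over representatives of the nonzero cosets of
$\ZZ$. Put $L_i=F_i\rtimes W$, and
$$
\Pi_u=\langle u,c\rangle=\langle u,wuw^{-1}\rangle .
$$
The free group on $u$ and $wu^\alpha$ is an HNN extension of $\Pi_u$
with stable letter $wu^\alpha$. Expanding a reduced word in this
extension, we obtain
\begin{equation}
\label{normalform}
f_0\,u^{\pm\alpha}f_1\cdots u^{\pm\alpha}f_k,\qquad
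f_i\in w^{-\delta_i}\Pi_u w^{\delta_i'},\qquad
\delta_{i+1}=1-\delta_i',
\end{equation}
where $\delta_i,\delta_i'\in\{0,1\}$ and $f_i\notin\langle u\rangle$
for $0<i<k$. This is reduced in the amalgam, so $K_{u,\alpha}$ is
indeed free. We call $(\delta_i,\delta_i')$ the \emph{type} of $f_i$.

Every slope of $F$ other than $a$ is equivalent under $W$ to a unique
\emph{positive} slope. These are $x$ and $y$, for which we use the
frames $(x,y)$ and $(y,x)$, and the slopes $u=u_0w$, where $(u_0,w)$
is obtained from $(x,y)$ by the moves $(p,q)\mapsto(pq,q)$ and
$(p,q)\mapsto(p,qp)$. For these we use the frame $(u,w)$. The moves
preserve the commutator, so $u_0w=c\,wu_0$. Both words being
positive, we have
\begin{equation}
\label{standard}
u=xye,\qquad wuw^{-1}=yxe
\end{equation}
for a positive word $e$, possibly empty.

In the Cayley graph of $\ol F$ every edge lies on one square, every
vertex lies on two, and the squares form a tree. Two consecutive
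letters of a reduced word lie on the same square exactly when their
signs are opposite. The diagonals of the squares have two spellings,
$$
xy^{-1}=yx^{-1},\qquad x^{-1}y=y^{-1}x,
$$
and in both cases $r_y$ exchanges the two words in $F$.

\begin{lemma}
\label{separation}
Let $u$ be a positive slope with frame $(u,w)$. Let $f,f'$ be
elements of types $(\delta,\delta')$ and $(\epsilon,\epsilon')$ with
the same image in $\ol F$. If $u\neq x,y$ then $f=f'$. If $u$ is $x$
or $y$ and $\delta=\epsilon$, then $f=f'$ and $\delta'=\epsilon'$. In
this second case $r_u$ changes the type $(\delta,\delta')$ to
$(1-\delta,1-\delta')$.
\end{lemma}

\begin{proof}
Call a reduced word \emph{legal} if each change of sign in it is the
middle of a subword which is a cyclic permutation of $c^{\pm1}$. A
legal word follows a geodesic in the tree of squares. It does not
begin with a diagonal, and the spelling of each diagonal is
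determined by the preceding letter. So legal words with the same
image in $\ol F$ are equal.

Let $u\neq x,y$. By (\ref{standard}), the elements of $\Pi_u$ are
read along closed reduced paths in a graph formed by two parallel
paths $xy$ and $yx$ and a return path $e$. The sign changes only on
turning from one parallel path into the other, so these elements are
legal. Write $f=w^{-\delta}\pi w^{\delta'}$ with $\pi\in\Pi_u$. If
$f\notin\langle u\rangle$ and $N$ is large, then
$u^{-N}fu^N=w^{-\delta}\pi'w^{\delta'}$, where $\pi'\in\Pi_u$ begins
with negative letters and ends with positive ones. Since $w$ is
positive, this word is legal. It is also legal if
$f\in\langle u\rangle$. The same holds for $f'$, hence $f=f'$.

If $u$ is $x$ or $y$, then $w=a^{\pm1}u$ and
$\Pi_u=\langle u,a^{\pm1}ua^{\mp1}\rangle$. This group maps
isomorphically onto a subgroup of index two of
$\ol F=\langle u\rangle*\ZZ/2$ which does not contain $w$. That
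proves the second assertion. The last one follows from
$r_u(w)=uw^{-1}u$.
\end{proof}

\begin{lemma}
\label{bands}
Let a closed path in a tree be a concatenation of $\ell$ geodesics,
and regard it as the boundary of a disc. Its edges can be joined in
pairs by disjoint chords, each joining two traversals of one edge of
the tree, so that the chords fall into at most $2\ell$ parallel
families. Each family joins an interval of one geodesic to an
interval of another.
\end{lemma}

\begin{proof}
Cancel backtracking edges successively. No chord joins a geodesic to
itself, so the chords joining two given geodesics are consecutive.
The pairs of geodesics which are joined are the edges of a simple
outerplanar graph with $\ell$ vertices.
\end{proof}

We use this for a relation of length $\ell$ in the fundamental group
of a graph of groups, each letter being written in reduced form as a
product of syllables. Label the chords by elements of the edge
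groups, so that the word around every region is a relation. The strip
between the extreme chords of a family is a \emph{band}. The
remaining regions are \emph{polygons}. Each polygon is a relation in
a vertex group, and together they contain $O(\ell)$ syllables and
chords. After lifting the labels, the norm of the given relation is
at most the sum of the norms of the bands and polygons.

\begin{proof}[Proof of proposition \ref{linear}]
Say that a set of letters in a group is \emph{good} if a product of
$\ell$ letters of finite norm always has norm $O(\ell)$. A good set
stays good if we add products of boundedly many letters. We find good
sets in $L_0,L_1,L_2,L$ and $E$ in turn.

\smallskip
\textbf{Step 1.} In $L_0$ take as letters the positive words and
their inverses, the powers of $c$, and the elements of norm at most
$2$. The last can be deleted at a cost of $2$ each. The others follow
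geodesics in the tree of squares, and we apply lemma \ref{bands}. A
polygon is conjugate to some $a^{2i}$, and has norm at most $2$.

If the two sides of a band contain no diagonal, they are equal.
Otherwise both come from powers of $c$. Apart from a common first or
last letter, they consist of consecutive diagonals, and the spelling
of each diagonal determines the next. So these two runs of diagonals
are equal or are exchanged by $r_y$, and the band has norm at most
$2$. Hence the set is good.

Elements of $S_0$ are products of boundedly many of these letters. We
may therefore move vertices and blocks by $W$ in what follows.

\smallskip
\textbf{Step 2.} In $L_1$ add as letters all elements of the groups
$\Pi_{u'}$, where $u'$ is a new vertex of a block $K_{u,\alpha}$ of
level $1$. We may assume that $u$ is positive. In the amalgam
defining $L_1$, the edge and vertex groups at $u$ are
$\langle u\rangle\subset A_u$ if $u\neq x,y$, and their direct
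products with $\langle r_u\rangle$ if $u$ is $x$ or $y$. So
$\ol L_1$ is the amalgam of $\ol F$ with the groups $A_u$, $u$
positive, along $\langle u\rangle$. By lemma \ref{separation} the
words (\ref{normalform}) stay reduced in $\ol L_1$, and
$K_{u,\alpha}$ injects in $\ol L_1$.

For an element of $\Pi_{u'}$, every syllable $f_i$ has the form
\begin{equation}
\label{syllable}
u^{n}\,w^{-\delta}c^{j}w^{\delta'}u^{n'} .
\end{equation}
To see this, regard $K_{u,\alpha}$ as the group of a hyperbolic
punctured torus, with base point near the puncture. The element is
represented by a geodesic arc disjoint from the closed geodesic $u'$,
and the syllables are its pieces between crossings with the closed
geodesic $u$. The geodesics $u$ and $u'$ cut the torus into
quadrilaterals, one of them punctured. Each piece lies in one
quadrilateral. Up to sliding its ends along $u$ and winding around
the puncture, it is therefore determined by the sides of $u$ on which
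it begins and ends. This gives (\ref{syllable}).

Apply lemma \ref{bands}. By (\ref{syllable}) and step 1, the polygons
have total norm $O(\ell)$. A band is a row of cells, alternately in
$A_u$ and in $F$, for a single $u$. The cells in $A_u$ are trivial.
If $u\neq x,y$, the cells in $F$ are trivial by lemma
\ref{separation}, because multiplication by powers of $u$ preserves
types. If $u$ is $x$ or $y$, conjugate one side of the band by $r_u$
if necessary, so that the first syllables in $F$ on the two sides
have the same $\delta$. By lemma \ref{separation} the first cell is
trivial and the values of $\delta'$ agree. By (\ref{normalform}) the
next values of $\delta$ agree, and so on. Thus every band has norm at
most $2$, and the set is good.

\smallskip
\textbf{Step 3.} For a block $K$ of positive level, let $K^\pm$ be
generated by $K$ and the stabilizer of the block in $W$. This
stabilizer has order at most $2$, and its generator reverses the
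orientation of $K$. An element of $K^\pm$ of finite norm would
centralize $K$ if $K$ injects in the quotient. So $K^\pm$ injects
whenever $K$ does.

In $L_2$ add as letters the elements of $K^\pm$, for the blocks of
level $2$. The edge group of the amalgam defining $L_2$ at a new
vertex $u'$ of a block $K$ of level $1$ lies in $K^\pm$, and so
injects in $\ol L_1$. Hence $\ol L_2$ is the corresponding amalgam
with $\ol L_1$ in place of $L_1$. The words (\ref{normalform}) stay
reduced, and the blocks of level $2$ inject.

Choose the frame $(u',w')$ so that $w'$ is also a new vertex of $K$.
Then the syllables in (\ref{normalform}) are products of at most
three letters of step 2. The same bound holds, up to a factor in $W$,
for the elements of the edge group. Indeed an element of $W$ fixing
the vertex $u'$ normalizes $\Pi_{u'}$ and permutes its peripheral
conjugacy classes, so the edge group lies in
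$(\Pi_{u'}\cup w'^{-1}\Pi_{u'})W$. Thus the polygons have total norm
$O(\ell)$. Each cell of a band lies in $K^\pm$ or in the vertex group
at $u'$. Both inject in $\ol L_2$, so the bands are trivial and the
set is good.

\smallskip
\textbf{Step 4.} The group $L$ is the amalgam of $L_2$ with groups
$E_K$ along the subgroups $K^\pm$, where $K$ runs over the blocks of
level $2$ modulo $W$, and $E_K$ is generated by $K^\pm$ and all the
blocks beyond $K$. The edge groups inject in $\ol L_2$, so $\ol L$ is
the amalgam of $\ol L_2$ with the same groups $E_K$. Add all their
elements as letters. Each letter is now a single syllable and the
chords are letters, so lemma \ref{bands} and step 3 show that the set
is good.

Every generator $p_\omega,q_\omega$ of $L$ is a product of boundedly
many letters. This is clear in levels at least $2$. In levels $0$ and
$1$, the frames over one triangle differ by powers of $c$ and by a
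fixed finite set of moves. In level $0$ one of them has positive
entries, up to $W$. In level $1$ the entries of one of them are both
new vertices.

\smallskip
\textbf{Step 5.} By (\ref{small}) the elements of finite norm in
$S_0\subset L$ form the subgroup $\langle\sigma^2\rangle$, which is
normal in $S'$. Using (\ref{far}), we see that $\ol E$ is the amalgam
of $S'/\langle\sigma^2\rangle$ with $\ol L$ and the groups
$E_k/\langle\sigma^6\rangle$. Add as letters all elements of $S'$ and
of the $E_k$. As in step 4, and since $\|\sigma^{2i}\|\leq2$, the set
is good. All generators of $E$ are products of boundedly many
letters, and this proves the first assertion.

Every generator moves the central vertex of the tree of this last
amalgam by at most $2$. Take $c'\in\up\langle c\rangle$ which is not
an ordinary power of $c$. Neither $y$ nor $c'$ lies in the image of
$S_0$, so $g=yc'$ has translation length $2$ on the tree. This proves
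the second assertion.
\end{proof}

\section{Proof of proposition \ref{orbifold}}
\label{prooforbifold}

We first show that $G=G_m$ is hyperbolic and infinite for almost all
$m$. We use the local-to-global principle of Gromov \cite[6.8.M]{Gr},
in the form proved by Papasoglu \cite{Pap}. Given $\ell_0$ and
$\lambda_0$, there are $N$ and $\lambda_1$ with the following
property. Suppose that a finite presentation has relators of length
at most $\ell_0$, and that every trivial word $\word$ of area at most
$N$ has area at most $\lambda_0|\word|$. Then every trivial word has
area at most $\lambda_1|\word|$. In particular the Cayley graph is
$\delta$-hyperbolic, with $\delta$ depending only on $\ell_0$ and
$\lambda_0$.

Let $\word_m$ be trivial words in $G_m$, of bounded length and
bounded area. They define a word in $\Gamma_\infty$, of some length
$\ell$, which is trivial in $\ol\Gamma_\infty$. By proposition
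\ref{linear} it is a product of at most $\lambda\ell$ conjugates of
$r_x$ and $r_y$. The same is then true of $\word_m$ in $\Gamma^\pm$,
for almost all $m$. By lemma \ref{area} the area of $\word_m$ is at
most $\lambda_0\ell$, where $\lambda_0\geq1$ does not depend on the
bounds we started with. Take $N$ for this $\lambda_0$. A word
violating the hypothesis of the principle has length and area at most
$N$, so for almost all $m$ there is none. Hence $G_m$ satisfies a
linear isoperimetric inequality with bounded constant, and is
$\delta$-hyperbolic with $\delta$ independent of $m$.

It follows that a word which is trivial in almost all $G_m$ is
trivial in $\ol\Gamma_\infty$. So the length of an element of
$\ol\Gamma_\infty$ equals the length of the corresponding element of
$G_m$ for almost all $m$. Let $g$ be as in proposition \ref{linear}.
Since $|g^i|\geq i$, there is a power $h=g^{2^k}$ with
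$|h^2|>|h|+2\delta$. The same inequality holds in almost all $G_m$,
and in a $\delta$-hyperbolic group it forces $h$ to have infinite
order \cite[chap.\ 9, lemme 2.2]{CDP}. Fix $m$ such that $G$ is
infinite and hyperbolic.

Now we construct $\SY$. The twist $\sigma^2$ acts on $Y$ by
$s\mapsto\zeta s$, fixing $V_{v_0}$ pointwise. Take the orbifold
quotient of $Y$ by this action, and remove the orbifold structure
along the image of $V_{v_0}$. That is, divide each chart by the group
generated by the complex reflections in the branches of $V_{v_0}$.
Call the result $\SY$, and let $\SC$ be the image of $V_{v_0}$. Then
$$
\pi_1(\SY)=(\Gamma\rtimes\langle\sigma^2\rangle)/
\langle\!\langle\sigma^2\rangle\!\rangle .
$$
In $G$ we have $\sigma^2=1$ and $\rho=a$, so $\pi_1(\SY)$ maps onto
$G$. This proves (i).

At the node of $V_{v_0}$ the chart of $Y$ has coordinates $z_1,z_2$
with $s=z_1z_2$, and isotropy group $\mu_6$, generated by a conjugate
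of $a$. The new chart has coordinates $z_1^3,z_2^3$ and isotropy
group $\{\pm1\}$. At $o$ the new chart has coordinates $s^3,t$, and
$\mu_d$ acts with weights $3,1$. In particular the new charts are
smooth. The curve $\SC$ is given by $s^3=0$. It is ample, and its
normalization has cone points of orders $2,2,d$. This proves (ii).

Let $\chi:F\to\ZZ/2$ be given by $\chi(a)=1$ and $\chi(y)=0$. The
slopes on which $\chi$ vanishes are those lying over white vertices,
since each triangle of $\SF$ has exactly one vertex of either kind.
Hence $\SN$ preserves $\chi$, and so does $\sigma^2$. On the
stabilizer of $\chi$ in $\SA$, the formula $f\beta\mapsto\chi(f)$,
for $f\in F$ and $\beta\in\SB$, defines a homomorphism. It kills
$\sigma^2$. It also kills $\SN$, because every twist is conjugate
under $F$ to an element of $\SB$. So $\chi$ defines a line bundle
$\SL_\chi$ of order two on $\SY$. The isotropy group acts trivially
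on it at $o$, and nontrivially at the node of $\SC$.

Let $\SO(1)$ be the line bundle of which $t$ is a section, and put
$\SL=\SO(1)\otimes\SL_\chi$. The isotropy group at $o$ acts
faithfully on $\SO(1)$, and the one at the node of $\SC$ acts
trivially. So both act faithfully on $\SL$. The only nontrivial
elements of isotropy groups which fix a curve are the reflections of
order $3$ in $t=0$. They act nontrivially on $\SO(1)$ and trivially
on $\SL_\chi$. This proves (iii), and finishes the proof of
proposition \ref{orbifold}.

\end{document}
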